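# The crossover from weak to strong disorder in mean-field first passage percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Give the edges of the complete graph on $n$ vertices independent costs $E^{s_n}$, with $E$ exponential. The length of optimal paths was known for $s_n=o(n^{1/3})$ and for the minimum spanning tree ($s_n=\infty$). We treat the whole range in between. If $s_n/n^{1/3}\to\theta\in(0,\infty]$, the shortest-path tree, rescaled by $n^{-1/3}$, converges to a compact real tree $\mathscr T_\theta$ of dimension 3. A typical optimal path equals the minimum spanning tree path with high probability if and only if $\theta=\infty$. The results hold for a general class of costs and for rank-one random graphs. These include scale-free graphs with degree exponent $\tau\in(3,4)$, where 3 is replaced by $D=(\tau-1)/(\tau-3)$. Below the critical window, optimal paths have asymptotically $s_n\log(n/s_n^D)$ edges. For these graphs, this proves the crossover law predicted in the physics literature.

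## 1. Introduction

### 1.1 Previous results

In first passage percolation the edges of a graph carry independent costs. The *geodesic* $\Gamma(y,z)$ is the cheapest path from $y$ to $z$. The *hopcount* $H_n$ is the number of edges of the geodesic between two typical vertices.

On the complete graph with costs $E^s$, Bhamidi and van der Hofstad [4] proved a central limit theorem for $H_n$ when $s$ is fixed, and asked what happens as $s$ grows. Eckhoff, Goodman, van der Hofstad and Nardi [10] proved that, if $s_n\to\infty$ and $s_n=o(n^{1/3})$, then
$$\frac{H_n-s_n\log(n/s_n^3)}{s_n\sqrt{\log (n/s_n^3)}}\xrightarrow{d}N(0,1).\tag{1.1}$$
They left larger $s_n$ open, and conjectured that the central limit theorem fails for $s_n\gg n^{1/3}$.

When $s=\infty$ (*strong disorder*), geodesics are the paths of the minimum spanning tree (MST). The following is known about this tree.

- On the complete graph, it has diameter of order $n^{1/3}$ [2] and a Gromov–Hausdorff–Prokhorov (GHP) scaling limit [1], whose Minkowski [1] and Hausdorff [8] dimensions are 3. Random 3-regular graphs give the same limit up to scale [3].
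- For rank-one graphs under moment conditions, Safsafi [14] obtained the order $n^{1/3}$.
- For rank-one graphs with degree exponent $\tau\in(3,4)$, Bhamidi and Sen [5] proved Gromov–Hausdorff convergence at scale $n^{(\tau-3)/(\tau-1)}$ and found the Minkowski dimension. They left GHP convergence and typical distances open.

Physicists have predicted the full picture [6, 9, 11, 16]. In strong disorder the hopcount should be of order $\ell=n^{1/3}$, or $\ell=n^{(\tau-3)/(\tau-1)}$ when $\tau\in(3,4)$. At disorder strength $s$, the law of $H_n/\ell$ should depend on the costs only through $\theta=s/\ell$. It should be of order $\theta\log(1/\theta)$ for small $\theta$. We prove these predictions for the complete graph and for rank-one graphs.

### 1.2 The model

Fix a non-increasing function $W:(0,1]\to[1,\infty)$ of one of two kinds:

- **(I)** $\int_0^1W^3<\infty$. Put $\beta=1$.
- **(II)** $W(x)\sim c\,x^{-1/(\tau-1)}$ as $x\downarrow0$, with $\tau\in(3,4)$. Put $\beta=\tau-3$.

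Set
$$w_i=W(i/n),\qquad \Sigma=\sum_{i\le n}w_i^2\asymp n,\qquad D=1+2/\beta,\qquad \ell=n^{1/D}.$$
Thus $D=3$ in case (I) and $D=(\tau-1)/(\tau-3)$ in case (II).

Fix $b\in(1,\infty]$. For each pair $\{i,j\}\subset[n]$ take an independent Poisson process on $(0,b)$ of rate $w_iw_j/\Sigma$. Each point is an edge $e$ between $i$ and $j$, and its position is the *label* $X_e$. The cost of $e$ is $f(X_e)$, where $f=f_n:(0,\infty)\to(0,\infty)$ is continuous and strictly increasing, normalised by $f(1)=1$. We assume that, for a sequence $s=s_n\to\infty$:

- **(F1)** $f(1+t/s)\to e^t$ for every $t\in\mathbb R$.
- **(F2)** For every $L>1$ there is $c_L>0$ such that $f(y)\ge e^{c_Ls(y-x)}f(x)$ for $1/L\le x\le y\le L$ and all large $n$.

If $W\equiv1$ and $b=\infty$, only the lowest edge of each pair matters, and we get the complete graph in the parametrisation of [10]. Costs $E^s$ correspond to $f(x)=x^s$. The $n$-independent costs $\exp(-E^{-\alpha})$ correspond to $s_n=\alpha n^\alpha$.

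If $b<\infty$, we get a supercritical Erdős–Rényi or Norros–Reittu multigraph with i.i.d. uniform labels. The physicists' costs are $f(x)=e^{s(x-1)}$.

Let $\mathcal V$ be the largest component. *Typical* vertices $o,v,v'$ are independent uniform vertices of $\mathcal V$, and $H_n$ is the number of edges of $\Gamma(v,v')$. The *shortest-path tree* $\mathcal S$ is the union of the geodesics from $o$. We root it at $o$, and give it its graph distance divided by $\ell$ and the uniform probability measure $\nu$.

### 1.3 Results

**Theorem 1 (scaling limit).** *Suppose $s/\ell\to\theta\in(0,\infty]$.*

1. *The tree $\mathcal S$ converges in law, in the rooted GHP topology, to a compact real tree $\mathscr T_\theta$ whose law depends only on $W$ and $\theta$.*
2. *Consequently $H_n/\ell\xrightarrow{d}\mathsf H_\theta$, the distance from the root of $\mathscr T_\theta$ to a random point. Moreover $\mathsf H_\theta>0$ almost surely.*
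3. *The MST of $\mathcal V$, rooted and rescaled in the same way, converges to $\mathscr T_\infty$.*
4. *Almost surely, $\mathscr T_\theta$ has Hausdorff and Minkowski dimension $D$.*

The limit is built in Section 5 from a first passage percolation on the continuum critical random graph.

**Theorem 2 (threshold for strong disorder).** *The geodesic between two typical vertices equals their MST path with probability tending to one if and only if $s/\ell\to\infty$.*

**Theorem 3 (below the window).** *Suppose $s/\ell\to0$, and $f(y)\ge(y/x)^{cs}f(x)$ for some $c>0$ and all $1\le x\le y<b$. (For $b<\infty$ the last condition follows from (F2).) Then*
$$\frac{H_n}{s\log(n/s^D)}\xrightarrow{\mathbb P}1 .$$

**Corollary 4 (the crossover law).** *The law of $\mathscr T_\theta$ is continuous in $\theta\in(0,\infty]$. As $\theta\downarrow0$,*
$$\frac{\mathsf H_\theta}{\theta\log(1/\theta)}\xrightarrow{\mathbb P}D .$$
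*For the complete graph, moreover, $\big(\mathsf H_\theta-3\theta\log\frac1\theta\big)\big/\big(\theta\sqrt{3\log\frac1\theta}\big)\xrightarrow{d}N(0,1)$.*

Two special cases on the complete graph were known: the statements about the MST itself [1, 8], and Theorem 3, which is weaker than (1.1). To my knowledge, no limit theorem for the hopcount was known for finite $s_n\gtrsim n^{1/3}$. On scale-free graphs none was known for any $s_n\to\infty$. Theorem 1(3) also gives, for our weights, the GHP convergence and the typical distances left open in [5]. We do not treat $\tau\le3$, $\tau=4$, or the configuration model.

The main tool is a comparison between geodesics and the MST that holds on every graph (Section 2). We combine it with a sequence of percolation levels, as in [2], and with approximation by the critical window, as in [1]. Theorem 3 uses Sellke's construction of epidemics [15]. There, two explorations are stopped at a size suggested by the "freezing" of [10].

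**Conventions.** Paths are self-avoiding, and $|\omega|$ is the number of edges of a path $\omega$. We write $G(x)$ for the graph of edges with label at most $x$, and $G-B$ for $G$ with the vertex set $B$ deleted. We put
$$w(B)=\sum_{i\in B}w_i,\qquad \sigma(B)=\Sigma^{-1}\sum_{i\in B}w_i^2 .$$
Constants $c,C$ do not depend on $n$ or on the level $k$ introduced below. Throughout $n$ is large, and "whp" means with probability tending to one. By (F2) and monotonicity,
$$\int_0^xf\le C_L\,f(x)/s\qquad(1/L\le x\le L).\tag{1.2}$$

## 2. Geodesics and the minimum spanning tree

Let $T$ be the minimum spanning forest, and $P(y,z)$ its path from $y$ to $z$. Every non-tree edge closes a unique *fundamental cycle* with $T$. For $e\in T$, let $R_e$ be the least label of a non-tree edge whose fundamental cycle contains $e$, and put
$$\phi_e=f(X_e)/f(R_e).$$
If there is no such edge, put $R_e=\infty$ and $\phi_e=0$.

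**Lemma 5.** *(a) Suppose $\Gamma=\Gamma(y,z)$ differs from $P=P(y,z)$, and let $x$ be the largest label of a non-tree edge of $\Gamma$. Then*
$$f(x)\le\sum_{e\in P\setminus\Gamma}f(X_e).$$
*Every $e\in P\setminus\Gamma$ lies on a cycle of $G(x)$ and satisfies $f(X_e)\le\phi_ef(x)$. In particular, $\Gamma=P$ whenever $\sum_{e\in P}\phi_e<1$.*

*(b) Let $b<\infty$. Given the unlabelled graph, $T$, and the labels of the non-tree edges, the labels $X_e$, $e\in T$, are independent and uniform on $(0,R_e\wedge b)$.*

*Proof.* (a) Optimality gives $f(x)\le\operatorname{cost}(\Gamma\setminus P)\le\operatorname{cost}(P\setminus\Gamma)$. The set $\Gamma\triangle P$ is the sum modulo 2 of the fundamental cycles of the non-tree edges of $\Gamma$. These cycles lie in $G(x)$, and each tree edge on them has $R_e\le x$.

(b) A spanning forest is the minimal one exactly when $X_e<R_e$ for each of its edges. For a fixed forest, the $R_e$ depend only on the other labels. ∎

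Conditioning as in (b) is standard in the study of minimal spanning forests; compare [13]. The lemma already shows that, on *any* finite connected graph with costs $U_e^s$ and $U_e$ i.i.d. uniform, $\mathbb P(\Gamma\ne P\mid T)\le|P|/(s+1)$.

## 3. Percolation estimates

Define
$$\psi(u)=\frac1\Sigma\sum_iw_i(e^{-uw_i}-1+uw_i),\qquad\text{so that}\qquad\psi'(u)=\frac1\Sigma\sum_iw_i^2(1-e^{-uw_i}).$$
We use the following elementary facts, in which $\kappa>0$ is a constant:
$$\sum_{w_i>y}w_i^2\le Cny^{-\beta},\qquad\sum_{w_i\le y}w_i^3\le Cny^{1-\beta},\qquad\psi'(u)\le Cu^\beta;\tag{3.1}$$
$$\psi(u)\ge cu^{1+\beta}\quad\text{for }\ell^{-1/\beta}\le u\le2;\tag{3.2}$$
$$\psi(u)\sim\kappa u^{1+\beta},\quad\psi'(u)\sim(1+\beta)\kappa u^\beta\quad\text{as }u\to0\text{ with }u\ell^{1/\beta}\to\infty.\tag{3.3}$$
In case (I) they follow from Taylor expansion and $w_i\ge1$. In case (II), $w_i\asymp(n/i)^{1/(2+\beta)}$ and $\ell^{1/\beta}=n^{1/(2+\beta)}$, and they follow by comparing sums with integrals.

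An *$h$-arm* of a vertex is a path with $h$ edges starting there.

**Lemma 6.** *Fix $\Lambda\ge1$. Let $\varepsilon\ge1/\ell$, $x\le1+\Lambda\varepsilon\le2$ and $h=\lceil1/\varepsilon\rceil$. The following hold in $G(x)$, with $C=C(\Lambda)$.*

*(a) Vertex $i$ has an $h$-arm with probability at most $Cw_i\varepsilon^{1/\beta}$.*

*(b) Distinct vertices $i,j$ are within graph distance $2h$ with probability at most $Cw_iw_j/(n\varepsilon)$. They are connected with probability at most $Cw_iw_j\varepsilon^{2/\beta}$.*

*(c) Let $B$ be a fixed set with $x(1-\sigma(B))\le1-\beta\varepsilon/4$. The components $Q$ of $G(x)-B$ satisfy $\mathbb E\sum_Qw(Q)^2\le Cn/\varepsilon$. For $m\ge h$, the probability that $G(x)-B$ contains a path with $3m$ edges is at most $Cn\varepsilon^De^{-\beta\varepsilon m/2}$.*

*Proof.* For any set $B$, define
$$z_0=\infty,\qquad z_{m+1}=\frac x\Sigma\sum_{j\notin B}w_j(1-e^{-w_jz_m}).$$
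Then $i$ has an $m$-arm in $G(x)-B$ with probability at most $1-e^{-w_iz_m}$. This follows by induction: condition on the set of vertices having an $m$-arm that avoids $i$, and apply Jensen's inequality.

The sequence $z_m$ decreases, $z_1\le2$, and $z_{m+1}\le(1+\Lambda\varepsilon)z_m-\psi(z_m)$. While $z_m\ge C\varepsilon^{1/\beta}$, (3.2) gives $z_{m+1}\le z_m(1-cz_m^\beta)$, and hence $z_{m+1}^{-\beta}\ge z_m^{-\beta}+c\beta$. Thus $z_h\le C\varepsilon^{1/\beta}$, which proves (a).

The expected number of $m$-edge paths from $i$ to $j$ avoiding $B$ is at most
$$\frac{xw_iw_j}\Sigma\,[x(1-\sigma(B))]^{m-1}.$$
This gives the first claims of (b) and (c). Connected vertices at distance more than $2h$ have disjoint $h$-arms. So the van den Berg–Kesten (BK) inequality and $1/(n\varepsilon)\le\varepsilon^{2/\beta}$ complete (b).

In (c), $z_{m+1}\le(1-\beta\varepsilon/4)z_m$, so $z_m\le C\varepsilon^{1/\beta}e^{-\beta\varepsilon m/4}$ for $m\ge h$. A path with $3m$ edges contains $m$ vertices that each have two edge-disjoint $m$-arms. By the BK and Markov inequalities, this has probability at most $\Sigma z_m^2/m$. ∎

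We now introduce the levels
$$\lambda_k=(1+\beta/4)^{k/2},\qquad\varepsilon_k=\lambda_k/\ell,\qquad x_k=1+\varepsilon_k,\qquad G_k=G(x_k).$$
Note that $n\varepsilon_k^D=\lambda_k^D$. We consider $k_0\le k\le K$. Here $k_0$ is a large constant, and $K=K(n)$ is the last index with $\varepsilon_K\le\varepsilon_*$. The constant $\varepsilon_*$ is small, and in particular $x_{K+2}<2\wedge b$.

Let $\mathcal C_k$ be the component of $G_k$ of largest weight. Let $\mu_k$ be the probability measure on $\mathcal C_k$ proportional to $w$. Put
$$q_k=1\wedge\frac{\sum_Qw(Q)^2}{w(\mathcal C_k)^2},$$
where $Q$ runs over the components of $G_{k+2}-\mathcal C_k$.

**Lemma 7.** *We have $\mathbb Eq_k\le C\lambda_k^{-D}$. With probability at least $1-C\lambda_k^{-D}$, the following event $\mathcal A_k$ holds:*

- *$w(\mathcal C_k)\ge cn\varepsilon_k^{1/\beta}$ and $\mathcal C_k\subset\mathcal C_{k+1}$;*
- *every path in $G_{k+2}-\mathcal C_k$ has at most $C\varepsilon_k^{-1}\log\lambda_k$ edges.*

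*Proof.* Drop the index $k$ from $\varepsilon,x,\lambda$. We use the queue encoding of [7, 12]. Customer $i$ arrives at an independent exponential time $\xi_i$ of rate $w_i$, and needs service time $xw_i/\Sigma$ from a single server. During the service of $i$, each customer $j$ who has not yet arrived does so independently with probability $1-e^{-xw_iw_j/\Sigma}$. So the busy periods partition $[n]$ with the same law as the components of $G(x)$.

Write
$$A(u):=\frac1\Sigma\sum_iw_i\mathbf 1_{\{\xi_i\le u\}}=u+\mathcal M(u)-\frac1\Sigma\sum_iw_i^2(u-\xi_i)^+.\tag{3.4}$$
Here $\mathcal M$ is a martingale with $\mathbb E\mathcal M(u)^2=\psi'(u)/\Sigma$. The subtracted term is convex and increasing, with mean $\psi(u)$. The server is busy whenever $Z(u):=xA(u)-u>0$, and $Z-x\mathcal M$ is concave.

Let $u_*=(\varepsilon/\kappa)^{1/\beta}$, $u_1=\eta u_*$ and $u_2=(1-\eta)u_*$, with $\eta$ a small constant. We have $\mathbb EZ(u)=\varepsilon u-x\psi(u)$. So for suitable $k_0$ and $\varepsilon_*$, (3.3) gives
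$$\mathbb EZ(u_1),\ \mathbb EZ(u_2)\ge c\varepsilon u_*,\qquad\psi'(u_2)-\psi'(u_1)\ge(1+3\beta/4)\varepsilon .$$
The variances of $Z(u_1)$, $Z(u_2)$ and $\mathcal M(u_2)$ are at most $C\varepsilon/n\le C(\varepsilon u_*)^2\lambda^{-D}$. By Chebyshev's and Doob's inequalities and concavity, $Z>0$ on $[u_1,u_2]$ with probability at least $1-C\lambda^{-D}$.

Also, $\sigma(\{i:\xi_i\in[u_1,u_2]\})$ has mean $\psi'(u_2)-\psi'(u_1)$ and variance at most
$$\Sigma^{-2}\sum_iw_i^4e^{-u_1w_i}(1-e^{-u_2w_i})\le Cu_1^{-2}\psi'(u_2)/\Sigma\le C\varepsilon^2\lambda^{-D}.$$
Call a set $B$ *fat* if $w(B)\ge\Sigma(u_2-u_1)/x$ and $\sigma(B)\ge(1+\beta/2)\varepsilon$. We have shown that $G_k$ has a fat component with probability at least $1-C\lambda^{-D}$.

Condition on $B$ being the fat component containing the smallest vertex. Outside $B$ this conditions on a decreasing event. Moreover $x_{k+2}(1-\sigma(B))\le1-\beta\varepsilon/4$. By Harris's inequality, the bounds of Lemma 6(c) therefore apply to $G_{k+2}-B$.

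The first bound shows that $\sum_Qw(Q)^2/w(B)^2$ has mean at most $C\lambda^{-D}$. When this ratio is below 1, we have $B=\mathcal C_k\subset\mathcal C_{k+1}$. The second bound, with $m=\lceil C\varepsilon^{-1}\log\lambda\rceil$, controls the paths. ∎

## 4. How geodesics reach the critical window

### 4.1 The top level

Call an edge *high* if its label exceeds $x_K$. From a starting vertex, Prim's algorithm grows $T$ and Dijkstra's algorithm grows the shortest-path tree.

**Lemma 8.** *Whp the following hold.*

*(a) From every starting vertex, each algorithm uses at most $C\log n$ high edges before it reaches $\mathcal C_K$ or exhausts its component.*

*(b) $\mathcal C_K\subset\mathcal V$ and $|\mathcal V|\ge cn$.*

*(c) The path $P(v,v')$ meets $\mathcal C_K$.*

*Proof.* Condition on $G_K$ with its labels. By Lemma 7, we may assume that $w(\mathcal C_K)\ge cn$ and that all other components have weight at most $n^{2/3}$.

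Both algorithms examine the high edges from a reached vertex to the unreached vertices in increasing order of label. So a vertex reached through a high edge is chosen among the unreached vertices with probability proportional to $w$. Until $\mathcal C_K$ is reached, each such vertex lies in $\mathcal C_K$ with conditional probability at least $c$. A union bound gives (a).

By (a), components not containing $\mathcal C_K$ have $O(n^{2/3}\log n)$ vertices. By Cauchy–Schwarz, $|\mathcal C_K|\ge w(\mathcal C_K)^2/\Sigma\ge cn$. This gives (b).

For (c), by (b) we may take $v,v'$ uniform in $[n]$ and work on the event that both lie in $\mathcal V$. Let $B$ be the set reached by Prim's algorithm from $v$ before $\mathcal C_K$. It is a union of components of $G_K$. Whp $w(B)=o(n)$ and $v'\notin B$.

About the edges between $B$ and $[n]\setminus(B\cup\mathcal C_K)$, we have learnt only that some are absent. Hence Prim's algorithm from $v'$ reaches $B$ before $\mathcal C_K$ with probability at most $w(B)/w(\mathcal C_K)=o(1)$. If it does not, $P(v,v')$ meets $\mathcal C_K$. ∎

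### 4.2 Entry points

The forest $T$ contains a spanning tree $T_k\subset G_k$ of $\mathcal C_k$. For $y$ connected to $\mathcal C_k$, let $P_k(y)$ be the tree path from $y$ to $\mathcal C_k$, and $\pi_k(y)$ its endpoint. The *branches* are the components of $T-\mathcal C_k$ adjacent to $\mathcal C_k$.

Reveal $G_k$, the sampled vertices and all other edges, but hide the endpoint in $\mathcal C_k$ of each edge leaving $\mathcal C_k$. This determines $\mathcal V$. It also determines the branches, because $T\setminus T_k$ is the minimum spanning forest of the graph with $\mathcal C_k$ contracted. By the product form of the rates,
$$\text{given this information, the branches attach at i.i.d. points of law }\mu_k.\tag{4.1}$$

Let $\mathcal R\subset\mathcal C_k^2$ be determined by $G_k$. If $P(v,v')$ meets $\mathcal C_k$, then $v$ and $v'$ are not in the same branch. When $|\mathcal V|\ge cn$ we also have $1/|\mathcal V|\le C\mu_k(i)$ for all $i\in\mathcal C_k$, which covers sampled vertices lying in $\mathcal C_k$. Therefore
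$$\mathbb P\big(|\mathcal V|\ge cn,\ P(v,v')\text{ meets }\mathcal C_k,\ (\pi_kv,\pi_kv')\in\mathcal R\big)\le C\,\mathbb E\mu_k^{\otimes2}(\mathcal R).\tag{4.2}$$

Call $v,v'$ *$k$-far* if $P(v,v')$ meets $\mathcal C_k$ and the $G_k$-distance between $\pi_kv$ and $\pi_kv'$ exceeds $\ell/\lambda_k$.

**Lemma 9.** *For fixed $k$, $\ \limsup_n\mathbb P(v,v'\text{ are not }k\text{-far})\le C\lambda_k^{-D}$.*

*Proof.* Suppose $P(v,v')$ meets $\mathcal C_{j+1}$ but not $\mathcal C_j$. Then $\pi_{j+1}v$ and $\pi_{j+1}v'$ lie in one component of $G_{j+1}-\mathcal C_j$. On $\{|\mathcal V|\ge cn\}$, this has probability at most $C\mathbb Eq_j$ by (4.2). Sum over $k\le j<K$ and use Lemma 8. It follows that $P(v,v')$ misses $\mathcal C_k$ with probability at most $C\lambda_k^{-D}+o(1)$.

Next let $\mathcal R$ be the set of pairs in $\mathcal C_k$ within $G_k$-distance $1/\varepsilon_k$. By Lemma 6(b), $\mathbb E\sum_{(i,j)\in\mathcal R}w_iw_j\le Cn/\varepsilon_k$. Lemma 7 then gives $\mathbb E\mu_k^{\otimes2}(\mathcal R)\le C\lambda_k^{-D}$. Apply (4.2) again. ∎

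Let $\Phi(h)$ be the sum of $\phi_e$ over the first $h$ edges of $P(v,v')$, or over all its edges if there are fewer. We claim that
$$\mathbb P\big(\Phi(h)\ge\tfrac14\big)\le C/L+C_L\,h/s+o(1)\qquad\text{for every fixed large }L.\tag{4.3}$$
Put $b'=b\wedge L$. The graph $G(1/L)$ has a cycle with probability at most $\sum_{m\ge2}L^{-m}$. If $b=\infty$, a typical vertex outside $\mathcal C_K$ has an edge of $G(L)$ to $\mathcal C_K$, except with probability $Ce^{-cL}+o(1)$.

So we may assume that $v,v'$ are connected in $G(b')$ and that all $R_e\ge1/L$. Apply Lemma 5(b) to $G(b')$; both assumptions are measurable with respect to its conditioning. Since $\phi_e\le f(X_e)/f(R_e\wedge b')$, (1.2) bounds the conditional mean of each $\phi_e$ by $C_L/s$. Markov's inequality gives (4.3).

### 4.3 Confinement

From here to the end of Section 6, assume $s\ge c\ell$.

Let $\Xi_j$ be the total cost of those edges of $G_j$ that lie on a cycle of $G_{j+2}$. By the Mecke formula, Lemma 6(b) and (1.2),
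$$\mathbb E\,\Xi_j\le C\Sigma\varepsilon_j^{2/\beta}\int_0^{x_j}f\le C\lambda_j^Df(x_j)\le C\lambda_j^De^{-c\lambda_j}f(x_{j+1}).$$
Let $\mathcal E_k$ be the event that Lemma 8(a,b) holds, and that $\mathcal A_j$ and $\Xi_j<\frac12f(x_{j+1})$ hold for all $k\le j\le K$. Then $\mathcal E_k\subset\mathcal E_{k+1}$, and
$$\limsup_n\mathbb P(\mathcal E_k^c)\le C\lambda_k^{-D}.$$

Call $y$ *$k$-good* if $\sum_{e\in P_k(y)}\phi_e<\frac14$. In particular, every vertex of $\mathcal C_k$ is $k$-good. Write $\Gamma^j$ for geodesics in the graph $G_j$. Put $\delta_k=C\lambda_k^{-1}\log\lambda_k$, with $C$ large.

**Lemma 10.** *On $\mathcal E_k$ the following hold.*

*(a) If $y,z$ are $k$-good, then $\Gamma(y,z)\subset T\cup G_{k+1}$. It consists of the edges of $\Gamma^{k+1}(\pi_{k+1}y,\pi_{k+1}z)$ and of at most two paths with no interior vertex in $\mathcal C_{k+1}$. If $y,z\in\mathcal C_k$, then $\Gamma(y,z)\subset G_{k+1}$.*

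*(b) For fixed $k$ and large $n$, every geodesic or tree path in $\mathcal V$ with no interior vertex in $\mathcal C_k$ has at most $\delta_k\ell$ edges.*

*Proof.* (a) Suppose the label $x$ of Lemma 5(a) exceeds $x_{k+1}$. We have $P(y,z)\subset P_k(y)\cup T_k\cup P_k(z)$. By goodness, the edges of $P\setminus\Gamma$ in $P_k(y)\cup P_k(z)$ cost less than $f(x)/2$ in total.

The other edges of $P\setminus\Gamma$ belong to $G_k$ and lie on cycles of $G(x)$. If $x_{j+1}<x\le x_{j+2}$ with $k\le j\le K$, they cost at most $\Xi_j<f(x)/2$. If $x>x_{K+2}$, they cost at most $nf(x_K)\le ne^{-cs}f(x)<f(x)/2$. Either case contradicts Lemma 5(a). Hence $\Gamma\subset T\cup G_{k+1}$.

In $T\cup G_{k+1}$, every edge outside $G_{k+1}$ is a bridge. The remaining claims follow.

(b) First consider a geodesic from $y$ to $z$ that avoids $\mathcal C_K$. Let $d_y,d_z$ be the costs of reaching $\mathcal C_K$ from $y$ and from $z$. The geodesic costs at most $d_y+d_z+nf(x_K)$.

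Its parts at cost less than $d_y$ from $y$, or less than $d_z$ from $z$, contain $O(\log n)$ high edges by Lemma 8(a). The remaining vertices form a subpath of cost at most $nf(x_K)<f(x_{K+1})$. So only $O(\log n)$ edges of the geodesic lie outside $G_{K+1}$. By $\mathcal A_K$, it has $O(\log^2n)$ edges. The same bound holds for a tree path avoiding $\mathcal C_K$, since it lies in $P_K(y)\cup P_K(z)$.

Now let $\omega$ be a geodesic or tree path avoiding $\mathcal C_k$. Let $\omega_j$ be its part between its first and last visits to $\mathcal C_j$, so that $\emptyset=\omega_k\subset\dots\subset\omega_K$. We have $\omega_{j+1}\subset G_{j+2}$: by (a) for geodesics, and trivially for tree paths. So the vertices of $\omega_{j+1}\setminus\omega_j$ form at most two paths in $G_{j+2}-\mathcal C_j$. Therefore
$$|\omega|+2\le C\sum_{j\ge k}\varepsilon_j^{-1}\log\lambda_j+O(\log^2n)\le\delta_k\ell.\qquad∎$$

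If $\mathcal E_k$ holds and $v,v'$ are $k$-far, then $P_k(v)$ lies among the first $\delta_k\ell$ edges of $P(v,v')$. Apply Lemma 9 and (4.3), letting $n$, then $k$, then $L$ tend to infinity. This gives
$$\lim_{k\to\infty}\limsup_n\mathbb P(v\text{ is not }k\text{-good})=0.\tag{4.4}$$

## 5. Inside the critical window

We use the following result of Broutin, Duquesne and Wang [7]. For $W\equiv1$, see also [1]. The *surplus* of a connected graph is its number of edges minus its number of vertices, plus one.

**Theorem A.** *Fix $k$. The component $\mathcal C_k$, with its $G_k$-distance divided by $\ell$ and the measure $\mu_k$, converges in law in the GHP topology to a compact space $\mathscr G_{\lambda_k}$ whose measure has full support. The surplus of $\mathcal C_k$ is tight.*

In the notation of [7], take weights $x_kw_i\,w([n])/\Sigma$, $a_n=\ell^{1/\beta}$ and $b_n=\ell a_n$. Then $a_nb_n=n$, the ratio $b_n/a_n^2$ converges, and $w_1=O(a_n)$. Two further hypotheses are needed there.

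- The rescaled Laplace exponent must converge. This amounts to convergence of $b_n\psi(\cdot/a_n)$, which is immediate in cases (I) and (II).
- The associated Galton–Watson process with $\lfloor a_n\rfloor$ ancestors must die within $O(\ell)$ generations with probability bounded below. This is the bound $z_{\lceil\ell\rceil}\le C/a_n$ from the proof of Lemma 6.

Parallel edges add $O(1)$ to the expected surplus.

**Lemma 11.** *Fix $k$ and $\eta>0$. Let $m_n$ be the least $\mu_k$-mass of a ball of radius $\eta\ell$ in any spanning tree of $\mathcal C_k$ contained in $G_k$. Then $1/m_n$ is tight.*

*Proof.* For $G_k$-balls this follows from Theorem A. A spanning tree omits $p$ edges, where the surplus $p$ is tight. A tree ball of radius $\eta\ell$ is either the whole tree, or contains a path of $\lfloor\eta\ell/2\rfloor$ edges from its centre.

Put $h=\eta\ell/(10p+10)$. Each of the $2p$ endpoints of omitted edges is within tree distance $h$ of at most $2h+1$ vertices of this path. So some vertex of the path is farther than $h$ from all of them. Its $G_k$-ball of radius $h$ is also a tree ball, and lies inside the original ball. ∎

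**The continuum model.** On the arcs of $\mathscr G_\lambda$, place a Poisson process of marks with values $t\in(-\infty,\lambda)$ and intensity $\text{length}\otimes dt$. For $\theta<\infty$, the cost of an arc is
$$\sum_{\text{marks on the arc}}e^{\theta t}.$$
For $\theta=\infty$, the more expensive of two arcs is the one containing the highest mark of their symmetric difference.

Sample $a_0,a_1,\dots$ independently from the measure of $\mathscr G_\lambda$. Let $\omega_i$ be the cheapest arc from $a_0$ to $a_i$. Declare the distance between $a_i$ and $a_j$ to be the length of $\omega_i\triangle\omega_j$. Let $\mathscr T_{\theta,\lambda}$ be the limit in law, as $m\to\infty$, of $\{a_0,\dots,a_m\}$ with this distance, root $a_0$ and the empirical measure. The next proof shows that these objects are well defined.

Let $\mathcal S_k$ be the shortest-path tree of $\mathcal C_k$ in the graph $G_k$, from a root of law $\mu_k$. Give it its graph distance divided by $\ell$ and the measure $\mu_k$.

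We twice use the *principle of accompanying laws*. In a complete separable metric space, suppose that $X_{n,m}\to Y_m$ in law for each $m$, and that $\lim_m\limsup_n\mathbb P(d(X_{n,m},X_n)>\eta)=0$ for all $\eta>0$. Then $X_n$ and $Y_m$ converge in law to a common limit.

**Proposition 12.** *If $s/\ell\to\theta\in(0,\infty]$, then $\mathcal S_k\to\mathscr T_{\theta,\lambda_k}$ in law, in the rooted GHP topology.*

*Proof.* Let $a_0$ be the root, and sample $a_1,\dots,a_m$ from $\mu_k$. By Lemma 11 and the law of large numbers, these points with their empirical measure approximate $\mathcal S_k$ in GHP distance. The approximation holds in probability as $m\to\infty$, uniformly in large $n$. So it suffices to prove joint convergence of the distances
$$\ell^{-1}\,\big|\Gamma^k(a_0,a_i)\,\triangle\,\Gamma^k(a_0,a_j)\big|.$$

Given the unlabelled graph, the labels are i.i.d. uniform on $(0,x_k)$. By passing to subsequences and using Skorokhod's representation, we may take the unlabelled pointed graphs to be deterministic, with bounded surplus, and convergent to a pointed space $\mathscr G$.

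*Geometry.* Repeatedly delete leaves other than the $a_i$, and call the result $\mathcal K_n$. It contains all paths between the $a_i$. Cutting it at the $a_i$ and at its branch points gives a bounded number of *segments*. Each has $O(\ell)$ edges, since the diameter is $O(\ell)$.

Along a further subsequence, the shape of $\mathcal K_n$ is constant and the rescaled segment lengths converge. Contract the *null* segments, those of limiting length zero. This gives a finite metric graph $\mathcal K$, isometrically embedded in $\mathscr G$.

The nearest-point retraction onto $\mathcal K_n$ is 1-Lipschitz, and constant on every ball disjoint from $\mathcal K_n$. By Arzelà–Ascoli, there is a continuous retraction $\mathscr G\to\mathcal K$ that is locally constant off $\mathcal K$. An excursion of a curve away from $\mathcal K$ must therefore end where it starts. Hence the arcs of $\mathscr G$ between the $a_i$ are exactly the finitely many such arcs of $\mathcal K$.

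*Costs.* On a segment of limiting length $l$, the points $\ell(X_e-1)$ converge to a Poisson process of rate $l$ on $(-\infty,\lambda_k)$. Different segments are independent. By (1.2), the edges of the segment with $\ell(X_e-1)<-\Lambda$ have expected total cost at most $C(\ell/s)f(1-\Lambda/\ell)$.

If $\theta<\infty$, this bound and (F1) show that the segment costs converge jointly to the sums $\sum e^{\theta t}$. These sums vanish on null segments. On the other segments they are independent, positive and atomless.

If $\theta=\infty$, the same bound and (F2) show that whp the non-null segments are ordered in cost by their highest labels. Consecutive cost ratios tend to infinity, and null segments are negligible in comparison.

In both cases the cheapest arc $\omega_i$ in $\mathcal K$ is almost surely unique. Every arc of $\mathcal K$ lifts to a path of $\mathcal K_n$ by adding null segments. Conversely, the image of every path of $\mathcal K_n$ contains an arc with the same ends. So, under a suitable coupling, $\Gamma^k(a_0,a_i)$ whp consists of the segments of $\omega_i$ and some null segments.

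The resulting limit is defined in terms of the pointed space $\mathscr G$ alone, so it does not depend on the subsequences. ∎

## 6. Proof of Theorem 1

### Convergence

Let $j=k+1$. By Lemma 6(b), $\mathbb Ew(\mathcal C_j)^2=O(n\ell)$ for fixed $j$, so $\nu(\mathcal C_j)\to0$ in probability.

Root $\mathcal S_j$ at $\pi_jo$ if $\mathcal C_j\subset\mathcal V$ and $o\notin\mathcal C_j$. Otherwise root it at an independent sample from $\mu_j$. By (4.1), $\mathcal S_j$ then has the law considered in Proposition 12. We show that
$$\lim_{j\to\infty}\limsup_n\mathbb P\big(d_{\rm GHP}(\mathcal S,\mathcal S_j)>\eta\big)=0\qquad\text{for all }\eta>0.\tag{6.1}$$

*Distances.* By (4.4), we may assume that $\mathcal E_k$ holds, that $o$ is $k$-good, and that $o\notin\mathcal C_j$. For $k$-good $y$, Lemma 10 gives
$$|\Gamma(o,y)\,\triangle\,\Gamma^j(\pi_jo,\pi_jy)|\le2\delta_k\ell .$$
The distance between $y$ and $z$ in $\mathcal S$ is $\ell^{-1}|\Gamma(o,y)\triangle\Gamma(o,z)|$. So on the $k$-good vertices, the map $\pi_j:\mathcal S\to\mathcal S_j$ distorts distances by at most $4\delta_k$.

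This map fixes $\mathcal C_k$ and sends root to root. The set $\mathcal C_k$ together with the root is $\delta_k$-dense in $\mathcal S$ by Lemma 10(b), and in $\mathcal S_j$ by $\mathcal A_k$. Hence the rooted Gromov–Hausdorff distance is at most $C\delta_k$.

*Measures.* By (4.4), the $k$-good vertices carry almost all of $\nu$. So it remains to show that $\nu\circ\pi_j^{-1}$ is close to $\mu_j$ in the Prokhorov distance on $\mathcal S_j$.

Fix $\eta>0$. By the previous step, all $\mathcal S_j$ with $j$ large are Gromov–Hausdorff close, in probability, to one fixed $\mathcal S_{j_0}$. The latter is tight. So there is an $m$, *independent of $j$*, with the following property. For all large $j$ and then large $n$, with probability at least $1-\eta$, the tree $\mathcal S_j$ can be partitioned into $m$ sets of diameter at most $\eta$. Choose the partition as a function of $\mathcal S_j$.

Let $p_1,p_2,\dots$ be the $\nu$-masses of the branches at level $j$. The sum $\sum p_i^2$ is the conditional probability that $v,v'$ lie in the same branch. So Lemma 9 gives $\limsup_n\mathbb E\sum p_i^2\le C\lambda_j^{-D}$.

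Condition on the information in (4.1) and on $\pi_jo$. All branches except that of $o$ still attach at i.i.d. points. A variance computation gives, for each part $B$ of the partition,
$$\mathbb E\Big[\,|\nu(\pi_j^{-1}B)-\mu_j(B)|\ \Big|\ \cdot\ \Big]\le\nu(\mathcal C_j)+2\Big(\sum_ip_i^2\Big)^{1/2}.$$
Sum over the $m$ parts, and let $n\to\infty$, then $j\to\infty$, then $\eta\to0$. This proves (6.1).

By Proposition 12 and the principle of accompanying laws,
$$\mathcal S\xrightarrow{d}\mathscr T_\theta:=\lim_{k\to\infty}\mathscr T_{\theta,\lambda_k}.\tag{6.2}$$
The limit is a real tree, being a limit of trees with vanishing edge lengths. Its law depends only on $W$ and $\theta$. This proves (1), and the convergence in (2) follows.

If $\mathcal E_k$ holds and $v,v'$ are $k$-good and $(k+1)$-far, then $H_n>\ell/\lambda_{k+1}$ by Lemma 10(a). Hence $\mathsf H_\theta>0$ almost surely.

For (3), take $f(x)=x^{s_n}$, with $s_n\ge n$ so large that whp all geodesics are tree paths.

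### Upper bound on the dimension

On $\mathcal E_k$, every geodesic lies in $G_{k+1}$ apart from its first and last $\delta_k\ell$ edges. This follows from Lemma 10, by splitting the geodesic at its first and last visits to $\mathcal C_k$.

Consider vertices at mutual $\mathcal S$-distances greater than $10\delta_k$. All but at most one have depth greater than $5\delta_k$. The final $\lfloor5\delta_k\ell\rfloor$ edges of their geodesics from $o$ form disjoint paths. Each such path contains at least $1/\varepsilon_k$ vertices having two edge-disjoint $\lceil1/\varepsilon_k\rceil$-arms in $G_{k+1}$.

By Lemma 6(a) and the BK inequality, the expected number of such vertices is at most $Cn\varepsilon_k^{2/\beta}=C\lambda_k^D/\varepsilon_k$. So $\mathcal S$ contains more than $k^2\lambda_k^D$ points at mutual distances greater than $10\delta_k$ with probability at most $Ck^{-2}+o(1)$.

This bound passes to $\mathscr T_\theta$, because the event is open in the Gromov–Hausdorff topology. By Borel–Cantelli, the upper Minkowski dimension is at most $D$.

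### Lower bound on the dimension

Fix $k$. If $\mathcal E_k$ holds and $o$ is $k$-good, let $\nu_n'$ be the restriction of $\nu$ to the $k$-good vertices. Otherwise let $\nu'_n=0$.

Let $j>k$. The $\mathcal S$-path between two vertices charged by $\nu_n'$ lies in $T\cup G_j$. In that graph the edges outside $G_j$ are bridges. So if the two vertices are $j$-far, their $\mathcal S$-distance exceeds $1/\lambda_j$. By Lemma 9,
$$\limsup_n\ \mathbb E\,(\nu'_n)^{\otimes2}\{d_{\mathcal S}<1/\lambda_j\}\le C\lambda_j^{-D}\qquad(j>k).$$

The pairs $(\mathcal S,\nu_n')$ are GHP-tight. A subsequential limit is the metric space $\mathscr T_\theta$ with a measure $\nu'$ that satisfies the same bounds, by Fatou's lemma. Thus $\nu'$ almost surely has finite $D'$-energy for every $D'<D$.

By Frostman's energy criterion, the Hausdorff dimension is at least $D$ on $\{\nu'\neq0\}$. By (4.4), the probability of this event tends to one as $k\to\infty$. ∎

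## 7. Proof of Theorem 3

Put $N=n/s^D$, which tends to infinity, and define
$$F(y)=\operatorname{Leb}\{x\in(0,b):f(x)\le y\},\qquad m(a)=\int_0^be^{-af(x)}dx,\qquad a_*=e^{-\gamma},$$
where $\gamma$ is Euler's constant. We have $F(1)=1$. The hypothesis gives $F(y')\le(y'/y)^{C/s}F(y)$ for $1\le y\le y'$. Hence
$$F\text{ is }(C/s)\text{-Lipschitz on }[1,\infty),\qquad F(3y)\le(1+C/s)F(y)\quad(y\ge1).\tag{7.1}$$
Substituting $x=1+t/s$ and using dominated convergence,
$$s\,(m(a)-1)\to\int_{\mathbb R}\big(e^{-ae^t}-\mathbf 1_{\{t<0\}}\big)dt=\log(a_*/a).\tag{7.2}$$

By Lemma 8(b), we may take $v,v'$ uniform in $[n]$ and work on the event that both lie in $\mathcal V$. Fix a small $\eta>0$ and a large $M$. Call an event *likely* if its failure probability tends to zero as $n\to\infty$ and then $M\to\infty$. Fix $\chi$ with $\beta/(1+\beta)<\chi<\beta$, and put
$$u_j=2^{-j}Ms^{1+1/\beta}/n,\qquad\rho_j=2^{\chi j}/s\qquad\big(0\le j\le J:=\lfloor\log_2(Ms^{1/\beta})\rfloor\big),$$
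$$u_+=M^{-1/2}s^{-1/\beta}.$$
Then $nu_J\asymp s$, $\rho_J\to0$, and $\min_jn\rho_ju_j\to\infty$.

**Step 1: exposure.** Run Dijkstra's algorithm from a vertex $y$, with $V$ the set of other available vertices. Let $t_i$ be the time, that is the cost, at which $i$ is reached. Define the *exposure*
$$U(t)=\frac1\Sigma\sum_{t_i\le t}w_iF(t-t_i),$$
which is continuous and non-decreasing. Let $\mathsf t(u)$ be the first time $U$ reaches $u$.

An unreached vertex $i$ is reached at hazard rate $w_i\,dU$. So, following Sellke, we may take $t_i=\mathsf t(\xi_i)$, with $\xi_i$ independent exponentials of rate $w_i$. Then
$$U(t)=\int_0^{F(t)}\tilde A\big(U(t-f(x))\big)dx,\qquad\tilde A(u)=\frac1\Sigma\Big(w_y+\sum_{i\in V}w_i\mathbf 1_{\{\xi_i\le u\}}\Big).\tag{7.3}$$

We make two runs.

- The first starts from $v'$ and stops at time $r'=\mathsf t(2u_0)$, giving a ball $B'$.
- The second starts from $v$, in the graph with $B'$ deleted. Let $B$ be its ball at its own time $r=\mathsf t(2u_0)$.

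We have $\mathbb E\sigma(B')\le1/n+\psi'(2u_0)=o(1/s)$, so whp $v\notin B'$. In both runs, $1-\sigma(V)=o_{\mathbb P}(1/s)$ and $w_y=O_{\mathbb P}(1)$.

Put $\Delta(u)=\sup_{u'\le u}|\tilde A(u')-u'|$. Split the vertices at weight $(nu)^{1/(1+\beta)}$. Bound the heavy ones by their mean. For the light ones, use the decomposition (3.4) and Doob's inequality. By (3.1),
$$\mathbb E[\Delta(u)\mid y,V]\le w_y/\Sigma+u(1-\sigma(V))+Cu\big[(nu)^{-\beta/(1+\beta)}+u^\beta\big].$$
Apply Markov's inequality at dyadic values of $u$ and sum. The first two terms are deterministic given $y$ and $V$, and negligible. It follows that, for any fixed $\zeta>0$, it is likely that in both runs
$$\Delta(2u_j)\le\rho_ju_j\quad(0\le j\le J),\qquad\Delta(u)\le\zeta u/s\quad(u_0\le u\le u_+).\tag{7.4}$$

We may assume that both runs reach exposure $u_J$. Otherwise $b<\infty$ and the run exhausts a component of weight $O(s)$. For the first run, this contradicts $v'\in\mathcal V$. For the second, it requires an edge from that component to $B'$, which has probability $O(Ms^{2+1/\beta}/n)=O(M/N)$.

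**Step 2: growth.** Suppose that $\tilde A(u)\ge(1-\rho)u$ on $[p,q]$, and that $(1-\rho)\int_0^xe^{-af}>1$ for some $a>0$ and $x<b$. We claim that
$$\mathsf t(q)\le\mathsf t(p)+f(x)+a^{-1}\log(q/p).\tag{7.5}$$
Let $g(t)=p\exp\{a(t-\mathsf t(p)-f(x))\}$. Suppose there is a first $t\in[\mathsf t(p),\mathsf t(q)]$ with $U(t)\le g(t)$. Then $t\ge\mathsf t(p)+f(x)$, and (7.3) gives
$$U(t)\ge(1-\rho)\int_0^xg(t-f(x'))\,dx'>g(t),$$
a contradiction. So $U>g$ on this interval, which proves (7.5).

Take $[p,q]=[u_j,2u_j]$, $\rho=\rho_j$, $x=1+C_1\rho_j$ and $a=1/f(x)$. By (1.2), $\int_0^xe^{-af}\ge x-C/s$, so (7.5) applies for a large constant $C_1$. Summing over scales and using (F2), we get a constant $C_2$ such that
$$\mathsf t(2u_0)-\mathsf t(u_j)\le2(j+1)f(1+C_1\rho_j)\le f(1+C_2\rho_j).\tag{7.6}$$

**Step 3: the balls are shallow.** Consider a geodesic from the centre of one of the balls, inside that ball. Take its vertices reached during $[\mathsf t(u_j),\mathsf t(2u_j)]$. By (7.6), all but the last $\lceil1/\rho_j\rceil$ of them have a $\lceil1/\rho_j\rceil$-arm in $G(1+C_2\rho_j)$ through vertices reached later.

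When $i$ is reached, the edges among $i$ and the unreached vertices are still unexamined. Also $\mathbb P(\xi_i\le2u_j)\le2u_jw_i$. So by Lemma 6(a), the expected number of such vertices in the whole ball is at most
$$C\Sigma u_j\rho_j^{1/\beta}\le CMs\,2^{-j(1-\chi/\beta)}.$$
Only $O(s)$ vertices are reached before $\mathsf t(u_J)$, and $\sum_j\lceil1/\rho_j\rceil=O(s)$. So it is likely that all these geodesics have at most $M^2s$ edges.

**Step 4: ages.** Let $g_i=r-t_i$ be the *age* of $i\in B$, and define ages in $B'$ likewise. We claim that on (7.4),
$$w(B)\le CMs^{1+1/\beta},\qquad\sum_{i\in B}w_i|F(g_i)-1|\le CMs^{1/\beta},\tag{7.7}$$
and the same for $B'$. The first bound is immediate.

For the second, let $Y_\pm(t)=\Sigma^{-1}\sum_{t_i\le t}w_i(F(t-t_i)-1)^\pm$. For $t\le r$,
$$|Y_+-Y_-|=|U-\tilde A(U)|\le u_0/s .$$
On this range $Y_+$ is $(Cu_0/s)$-Lipschitz, by (7.1). Moreover
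$$\int_{-\infty}^rY_-\le Cu_0\int_0^1(1-F)=Cu_0\int_0^1f\le Cu_0/s .$$
So $Y_-$, and hence $Y_+$, is at most $Cu_0/s$ at some time in $[r-1,r]$. It follows that $Y_+(r)$, and hence $Y_-(r)$, is at most $Cu_0/s$. This proves (7.7).

**Step 5: the cost of the geodesic.** Fix $a$ with $a_*/(1+\eta^3)<a<a_*$. By (7.2) and its proof, we can choose $\Lambda$ and $\zeta$ such that
$$(1-\zeta/s)\int_0^{1+\Lambda/s}e^{-af}>1 .$$
Continue the second run. By (7.4) and (7.5), it reaches a set of weight at least $\Sigma u_+/2$ by time $r+a^{-1}\log N+O(1)$.

By (7.4) and (7.6), the vertices of $B'$ of age at most $f(1+C_2/s)$ have total weight at least $\Sigma u_0/2$. Consider their edges leaving $B'$ with labels in $(1+C_2/s,\,1+(C_2+1)/s)$. These are unexamined and cost $O(1)$. The number of them that end in the set just reached is Poisson, with mean at least $\Sigma u_0u_+/(4s)\ge c\sqrt M$. So it is likely that
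$$\operatorname{cost}\Gamma(v,v')\le r+r'+t_*,\qquad t_*:=(1+\eta^3)a_*^{-1}\log N.\tag{7.8}$$

**Step 6: counting paths.** Condition on the two runs up to times $r'$ and $r$, and assume (7.7). The geodesic meets $B'$ in a final segment and $B$ in an initial segment. We count the ways of joining the two balls that are compatible with (7.8).

A direct edge from $i\in B$ to $i'\in B'$ must have its label between $F(g_{i'})$ and $F(g_i+g_{i'}+t_*)$. Apply (7.1) with $y=\max(g_i,g_{i'},t_*)$. It shows that this interval has length at most
$$C\big(|F(g_i)-1|+|F(g_{i'})-1|+t_*/s\big).$$
By (7.7), the expected number of such edges is at most $CM^2t_*/N$, which tends to zero.

Otherwise the geodesic uses an edge leaving $B$, then $h\ge0$ edges outside $B\cup B'$, then an edge entering $B'$. An edge from a ball vertex $i$ to an outside vertex has label greater than $F(g_i)$. Subject to this, all these edges are unexamined. For each fixed $a>0$, (7.1) and (7.7) give
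$$I_B:=\sum_{i\in B}w_i\int_{F(g_i)}^be^{-a(f(x)-g_i)}dx\le C_aMs^{1/\beta},$$
and likewise for $B'$. By the exponential Markov inequality, the expected number of such connections with a given $h$ that satisfy (7.8) is at most
$$\frac{I_BI_{B'}}\Sigma\,e^{at_*}m(a)^h\le\frac{C_aM^2}{sN}\,e^{at_*}m(a)^h .$$

Sum this bound over $h\ge(1+\eta)s\log N$ with $a=(1+\eta)a_*$, and over $h\le(1-\eta)s\log N$ with $a=(1-\eta)a_*$. By (7.2), the two sums are at most $C_\eta M^2N^{\alpha_\pm+o(1)}$, where
$$\alpha_\pm=(1\pm\eta)\big(1+\eta^3-\log(1\pm\eta)\big)-1=-\eta^2/2+O(\eta^3)<0 .$$
Together with Step 3, it is therefore likely that
$$|H_n-s\log N|\le\eta s\log N+2M^2s+2 .$$
Since $N\to\infty$ and $\eta$ is arbitrarily small, the theorem follows. ∎

## 8. Proofs of Theorem 2 and Corollary 4

**Sufficiency in Theorem 2.** Let $s/\ell\to\infty$. By Theorem 1(3), $|P(v,v')|=O_{\mathbb P}(\ell)$. So (4.3) with $h=\lceil\sqrt{s\ell}\rceil$ gives $\sum_{e\in P(v,v')}\phi_e<1$ whp. By Lemma 5(a), $\Gamma(v,v')=P(v,v')$ whp.

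**Necessity in Theorem 2.** We may assume $b<\infty$. Indeed, equality whp for $b=\infty$ implies equality whp for $b=2$, because the largest component of $G(2)$ has linear size and contains the tree paths between its vertices. Pass to a subsequence along which $s/\ell\to\theta<\infty$.

If $\theta=0$, Theorem 3 gives $H_n=o_{\mathbb P}(\ell)$. By Lemma 9, $|P(v,v')|>\ell/\lambda_k$ with probability at least $1-C\lambda_k^{-D}-o(1)$, for each $k$. So the two paths differ whp.

Now let $0<\theta<\infty$. Fix $k$ such that $\mathcal A_k$ holds and $v,v'$ are $k$-far with probability at least $0.9$. Consider the balls of radius $\ell/(4\lambda_k)$ in $T_k$ around $\pi_kv$ and $\pi_kv'$. By Lemmas 7 and 11, with probability close to one, the product of their weights is at least a small constant times $\Sigma\ell$. Lemma 11 also shows that $T_k$ has diameter $O_{\mathbb P}(\ell)$.

Edges inside $\mathcal C_k$ with label above $x_k$ affect neither $T$ nor $\mathcal V$. So for a large constant $\Lambda$, with probability close to one, some such edge with label at most $1+\Lambda/\ell$ joins the two balls. Its fundamental cycle shares at least $\ell/(2\lambda_k)$ edges with $P(v,v')$. The expected number of edges on cycles of $G(1-\Lambda/\ell)$ is at most $\sum_m(1-\Lambda/\ell)^m\le\ell/\Lambda$.

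Hence, for $\Lambda$ large, with probability at least $1/2$ there is a non-tree edge such that:

- its label is at most $1+\Lambda/\ell$;
- its fundamental cycle has at most $\Lambda\ell$ edges;
- at least $\ell/(4\lambda_k)$ edges $e$ of this cycle lie on $P(v,v')$ and have $R_e\ge1-\Lambda/\ell$.

This event is determined by $v,v'$ and the conditioning of Lemma 5(b). Condition on that information, and choose such a cycle.

By (1.2), the edges of the cycle off $P(v,v')$ cost at most a constant $C'$ in total, with probability at least $1/2$. Independently, each edge in the third item has $X_e>R_e-1/\ell$ with probability at least $1/(2\ell)$. In that case it costs at least $\frac12e^{-\theta(\Lambda+1)}$. By the Poisson approximation, the total cost of these edges exceeds $C'$ with probability bounded away from zero.

When both events occur, going round the other side of the cycle is cheaper. So $\Gamma(v,v')\ne P(v,v')$ with probability bounded away from zero. ∎

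**Proof of Corollary 4.** Let $\theta_m\in(0,\infty)$ converge to $\theta\in[0,\infty]$. Take $b=\infty$ and $f(x)=x^s$. By Theorem 1, we can choose $n_m$ increasing so fast that the model with $n=n_m$ and $s=\theta_m\ell$ is as close in law to $\mathscr T_{\theta_m}$ as we wish, and $s\to\infty$.

If $\theta>0$, Theorem 1 along this sequence gives $\mathscr T_{\theta_m}\to\mathscr T_\theta$ in law. If $\theta=0$, apply Theorem 3, and (1.1) for the complete graph, using $s\log(n/s^D)=\ell\,D\theta_m\log(1/\theta_m)$. ∎
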